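\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\slt}{\mathfrak{sl}_2}
\DeclareMathOperator{\tr}{tr}

\title[Grothendieck's conjecture for Lam\'e and Heun equations]{Grothendieck's conjecture for Lam\'e and Heun equations over number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
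\maketitle

\begin{abstract}
Grothendieck's conjecture predicts that a Fuchsian equation over $\Qb$ has finite monodromy exactly when almost all of its $p$-curvatures vanish. The first open case is that of second order equations with four singular points $0,1,t,\infty$, and it includes the Lam\'e equations.

We prove the conjecture for every such equation for which the degree of $t$ exceeds $(2H(t)N)^C$. Here $H(t)$ is the height of $t$, $N$ is the conductor of the equation, and $C$ is an absolute constant. More precisely, at most $Q^C$ counterexamples over $\Qb$ can have $H(t)N\le Q$. The height of the accessory parameter is unrestricted.

The proof rests on (1) a zero estimate for the derivatives of the Painlev\'e VI tau function and (2) two bases for the space of these derivatives, one small at the infinite places and the other highly divisible at the finite places.
\end{abstract}

\small
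\tableofcontents
\normalsize

\section{Introduction and statements of results}

\subsection{Finite monodromy and $p$-curvature}
There are two ways to characterize the Fuchsian equations with finite monodromy. One is to list them, as Schwarz did for hypergeometric equations. The other, proposed by Grothendieck, is to recognize them from their reductions modulo primes.

Let $K$ be a number field. We normalize $|\cdot|_v$ to extend the usual or the $p$-adic absolute value, and we put $w_v=[K_v:\Q_v]/[K:\Q]$. For finite $v$, the letter $p$ denotes the residue characteristic, and $|\cdot|_v$ also denotes the Gauss norm on $K(x)$. Let $V$ be the differential module of a system $Y'=GY$ over $K(x)$, and define matrices $G_k$ by $Y^{(k)}=G_kY$. We say that \emph{the $p$-curvatures of $V$ vanish} if $|G_p|_v<1$ for almost all $v$. This holds if $V$ is regular singular with finite monodromy. The conjecture asserts the converse.

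\begin{theorem}\label{t:known}
A connection whose $p$-curvatures vanish is regular singular, with local monodromies of finite order \cite{Kat70}. Its monodromy group is finite in each of the following cases:
\begin{enumerate}
\item it is irreducible of rank two on $\mathbb P^1$ minus three points \cite{Kat72};
\item its monodromy group is virtually solvable \cite{CC, And04, Bost};
\item it has rank two and lives on a generic curve of genus $g\ge0$ with $m\ge0$ punctures \cite[Theorem 1.1]{PSW}.
\end{enumerate}
\end{theorem}

In (3), which builds on Shankar \cite{Sha}, the moduli of the curve are transcendental, and the $p$-curvatures are taken over the function field of these moduli. So (3) says nothing about a four-punctured line over $\Qb$. The conjecture is also known for Gauss--Manin connections, for rigid local systems on $\mathbb P^1$, and for privileged local systems \cite{Kat72, Kat96, EG}.

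\subsection{Lam\'e and Heun equations}
In Legendre form, the Lam\'e equation is
\begin{equation}\label{e:lame}
y''+\frac12\Big(\frac1x+\frac1{x-1}+\frac1{x-t}\Big)y'-\frac{n(n+1)x+B}{4x(x-1)(x-t)}\,y=0 .
\end{equation}
For this equation the listing problem is solved. Beukers and van der Waall \cite{BW} found the possible indices and groups. Chou, Wang and Wu \cite{CWW} then described and counted all the equations by means of spherical triangles, and asked how to recognize them on a given torus over $\Qb$. We take up the arithmetic form of that question:
\medskip

\centerline{\emph{Do the $p$-curvatures detect finite monodromy for equation \eqref{e:lame}?}}
\medskip

For $n\in\frac12+\Z$ the answer is yes, because vanishing $p$-curvatures exclude logarithmic solutions. For $n\in\Z$ it is yes by a theorem of the Chudnovskys \cite{CC}. For other rational $n$ the equation is not rigid, its monodromy is in general Zariski dense, and the question is open.

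\begin{definition}
A \emph{Heun module} is a pair $(t,V)$, where $t\in\Qb\setminus\{0,1\}$ and $V$ is a regular singular differential module of rank two over $\Qb(x)$ with trivial local monodromy outside $\{0,1,t,\infty\}$. Put
\[
R_v=\min\Big(1,\ \liminf_{k\to\infty}|G_k/k!|_v^{-1/k}\Big),\qquad N(V)=\prod_{v\nmid\infty}R_v^{-w_v}.
\]
We call $N(V)$ the \emph{conductor}. A Heun module is a \emph{counterexample} if its $p$-curvatures vanish and its monodromy group is infinite.
\end{definition}

Thus $R_v$ is the generic radius of convergence and $\log N(V)$ is Bombieri's global inverse radius \cite{And89, DGS}. The conductor is independent of $K$ and of the basis. It is finite when the $p$-curvatures vanish, by Lemma \ref{l:radius}.

\subsection{Summary of results}
Let $H(t)$ be the absolute multiplicative height of $t$.

\begin{theorem}\label{t:count}
There is an absolute constant $C$ such that, for every $Q\ge2$, there are at most $Q^C$ isomorphism classes of counterexamples $(t,V)$ with $H(t)N(V)\le Q$.
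\end{theorem}

There is no restriction on the field of definition, the exponents or the accessory parameter. The Galois conjugates of a counterexample are counterexamples with the same height and conductor, so we obtain the following criterion.

\begin{theorem}\label{t:crit}
Let $(t,V)$ be a Heun module with
\[
[\Q(t):\Q]>\big(2H(t)N(V)\big)^C .
\]
Then $V$ has finite monodromy if and only if its $p$-curvatures vanish.
\end{theorem}

For the four-punctured line, this replaces the transcendence of $t$ in Theorem \ref{t:known}(3) by a lower bound on its degree.

To make it concrete, let $t$ and $B$ in \eqref{e:lame} be algebraic integers, and let $n\in\Q$ have denominator $d$. Let $G$ be the companion matrix. Call a prime $p$ \emph{bad} if $p\mid 2d$, or if $|G_p|_v>|p|_v$ for some $v\mid p$.

\begin{corollary}\label{c:lame}
There is an absolute constant $C$ with the following property. Given $n$ and $s,H\ge1$, at most $(2dsH)^C$ pairs of algebraic integers $(t,B)$ with $H(t)\le H$ give an equation \eqref{e:lame} with infinite monodromy and at most $s$ bad primes. In particular, an equation with at most $s$ bad primes has finite monodromy as soon as
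\[
[\Q(t,B):\Q]>(2dsH(t))^C .
\]
\end{corollary}

For example, if $t$ is a root of unity whose order is large in terms of $d$ and $s$, then the conclusion holds for every algebraic integer $B$.

These results fall short of the full conjecture. They do not decide a given equation over $\Q$.

In \S\ref{ss:normal} we reduce to traceless Fuchsian systems with fixed exponents. In \S\ref{ss:bases} we introduce a space $L(T)$ of functions on the Painlev\'e VI phase space, together with its two bases ({\bf Proposition \ref{p:bases}}). In \S\ref{ss:zero} we bound how much an element of $L(T)$ can vanish along transcendental solutions ({\bf Proposition \ref{p:zero}}).

In \S\ref{ss:deform} we construct the isomonodromic deformation at all places of $K$, and we show that it is transcendental for a counterexample. In \S\ref{ss:local} we estimate the two bases ({\bf Proposition \ref{p:local}}). In \S\ref{ss:det} the product formula finishes the proof.

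\begin{remark}
The plan of attacking the conjecture through isomonodromy goes back to Kisin; see \cite{Sha, PSW, LL25, LL26}. Lam and Litt \cite{LL25} showed that vanishing $p$-curvatures force an integrality property of the deformation, and Lemma \ref{l:gauge}(2) is a form of this. Equation \eqref{e:bpz} is the known BPZ equation of isomonodromy theory, due to Suleimanov and Novikov \cite{Nov}. The zero estimate follows the pattern of Philippon \cite{Phi}, and the last step is an interpolation determinant in the sense of Laurent \cite{Lau}.
\end{remark}

\section{Isomonodromy aspect}

From now on $C$ denotes a positive absolute constant, which may change from line to line. We put $q=x(x-1)(x-t)$ and
\[
\kappa_v=\max\big(1,|t|_v,|t|_v^{-1},|t-1|_v^{-1}\big).
\]

\subsection{Conductors and normal forms}\label{ss:normal}
We work with Fuchsian systems
\begin{equation}\label{e:sys}
Y'=A(x)Y,\qquad A(x)=\frac{A_0}{x}+\frac{A_1}{x-1}+\frac{A_t}{x-t}.
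\end{equation}
The \emph{exponents} are the eigenvalues of $A_0$, $A_1$, $A_t$ and $A_0+A_1+A_t$.

\begin{lemma}\label{l:radius}
Let $v$ be a finite place.
\begin{enumerate}
\item $R_v\ge p^{-1/(p-1)}/\max(1,|G|_v)$.
\item If $|G|_v\le1$ and $|G_p|_v\le|p|_v$, then $|G_k/k!|_v\le p^{k/(p(p-1))}$ for all $k$.
\item Every exponent $\alpha$ of \eqref{e:sys} satisfies $|\alpha|_v\le\kappa_v^5/R_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $G_k$ is the image of $I$ under the $k$-th power of the operator $P\mapsto P'+PG$. This gives (1). The $p$-th power of this operator is $P\mapsto\sum_i\binom piP^{(i)}G_{p-i}$, which in case (2) has norm at most $|p|_v$. Hence $|G_k|_v\le|p|_v^{\lfloor k/p\rfloor}$, and (2) follows.

For (3), note that $q^kG_k$ is a polynomial of degree at most $2k$. Its value at $s\in\{0,1,t\}$ is $q'(s)^kA_s(A_s-1)\cdots(A_s-k+1)$. Its coefficient of $x^{2k}$ is the same falling product for $A_0+A_1+A_t$. So if $|\alpha|_v>1$, then $|\alpha|_v^k\le\kappa_v^{5k}|G_k/k!|_v$ for all $k$.
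\end{proof}

\begin{lemma}\label{l:normal}
A counterexample has irreducible monodromy, and none of its four local monodromies is scalar. It is represented by a system \eqref{e:sys} whose exponents are rational and at most $C$ in absolute value.
\end{lemma}

\begin{proof}
Irreducibility follows from Theorem \ref{t:known}(2). A scalar local monodromy could be removed by a rank one twist of finite order, contradicting Theorem \ref{t:known}(1). So each local monodromy has two distinct roots of unity as eigenvalues.

Take the logarithmic extension of $V$ whose residues have eigenvalues in $[0,1)$, say $\OO(a)\oplus\OO(b)$ with $a\ge b$. Then $|a+b|\le8$. The connection induces a nonzero map $\OO(a)\to\OO(b+2)$, so $a-b\le2$. If $a>b$, one of the two eigenlines of the residue at $\infty$ differs from the fibre of $\OO(a)$. The elementary modification along this line keeps the connection logarithmic and lowers $a-b$ by one. After at most two such steps and a twist by a bounded multiple of $\infty$, the bundle is trivial.
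\end{proof}

Fix rational numbers $\theta_0,\theta_1,\theta_t,\theta$, none of them in $\frac12\Z$. Put
\[
Z=\big\{(A_0,A_1,A_t)\in\slt^3:\ \det A_s=-\theta_s^2,\ \ A_0+A_1+A_t=\operatorname{diag}(\theta,-\theta)\big\}.
\]
The constants $C$ below do not depend on these four numbers.

\begin{proposition}\label{p:main}
Let $X\ge1$. Suppose that $J$ pairwise non-isomorphic counterexamples with $\log(H(t)N(V))\le X$ are represented by points of $Z$. Then $J\le e^{CX}$.
\end{proposition}

This is proved in \S\ref{ss:det}.

\begin{proof}[Proof of Theorem \ref{t:count}, assuming Proposition \ref{p:main}]
Take the models of Lemma \ref{l:normal}. By Lemma \ref{l:radius}(3), the least common denominator $d$ of the exponents is at most $Q^C$. So there are at most $Q^C$ choices for the exponents. Fix one of them.

Replace each $A_s$ by $A_s-\frac12\tr A_s$. This is a twist by a rank one module with finite monodromy. That module has radius $1$ if $p\nmid2d$, and radius at least $|2d|_v^2$ otherwise. The radius of a tensor product is at least the minimum of the two radii, so the conductor is multiplied by at most $4d^2$. After a constant conjugation the systems lie in one variety $Z$. Apply Proposition \ref{p:main} with $X=C\log Q$.
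\end{proof}

\subsection{Painlev\'e VI and two bases}\label{ss:bases}
Isomonodromic deformations of \eqref{e:sys} satisfy Schlesinger's equations. These define a polynomial vector field $D=t(t-1)\,d/dt$ on $\slt^3\times\C$ by
\[
DA_0=(t-1)[A_t,A_0],\qquad DA_1=t[A_t,A_1],\qquad DA_t=-DA_0-DA_1 .
\]
Put
\[
x_1=\tr A_0A_t,\quad x_2=\tr A_1A_t,\quad \omega=\tr A_0[A_1,A_t],\quad \sigma=(t-1)x_1+tx_2 .
\]
With a dot for $d/dt$, one has $\dot\sigma=x_1+x_2$ and $\ddot\sigma=\omega/(t(t-1))$. On $Z$, the identity $\omega^2=-2\det(\tr A_rA_s)_{r,s}$ becomes the $\sigma$-form of Painlev\'e VI \cite{JM}:
\begin{equation}\label{e:sigma}
t^2(t-1)^2\ddot\sigma^2=-4t(t-1)\dot\sigma^3+4(2t-1)\sigma\dot\sigma^2-4\sigma^2\dot\sigma+P_2,
\end{equation}
where $P_2\in\C[t][\sigma,\dot\sigma]$ has degree at most two in $\sigma,\dot\sigma$.

Let $\X$ be the irreducible threefold \eqref{e:sigma} with $t\ne0,1$. By the invariant theory of three vectors in $\slt$, it is the quotient of $Z\times(\C\setminus\{0,1\})$ by diagonal conjugation. We call a point of $\X$ \emph{irreducible} if its monodromy is irreducible. The residues then have no common eigenvector. So at such a point $\X$ is smooth, $Z$ is smooth of dimension three, and the quotient map is a submersion. Since the exponents are non-resonant, an irreducible point is determined by $t$ and its monodromy. The integral curves of $D$ are called \emph{leaves}. A leaf is \emph{algebraic} if it lies in an algebraic curve.

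\begin{definition}
Put $\D=D+\sigma$ and $h_k=\D^k(1)$. For an integer $T\ge0$, let $L(T)$ be the space of functions on $\X$ spanned by the $t^lh_k$ with $l+k\le T$.
\end{definition}

The tau function is defined by $D\tau=\sigma\tau$, so $h_k=D^k\tau/\tau$. The polynomial $h_k$ has degree at most $k$ in $t$, and $h_k-\sigma^k$ has degree less than $2k$ in the residues. Hence the $t^lh_k$ are linearly independent on $\X$. They are our first basis of $L(T)$. Note that $\D L(T)\subset L(T+1)$.

For the second basis, let $\Psi=(I+O(1/x))\,x^{\operatorname{diag}(\theta,-\theta)}$ be the normalized solution of \eqref{e:sys} at $\infty$. With $(a)_k=a(a+1)\cdots(a+k-1)$, write
\[
y=\Psi_{11}=\sum_{k\ge0}y_kx^{\theta-k},\qquad s_k=k!\,(-2\theta)_k\,y_k .
\]

\begin{proposition}\label{p:bases}
On $\X$, the difference $s_k-h_k$ is a $\Q$-linear combination of the $t^lh_a$ with $a<k$ and $l+a\le k$. So the $t^ls_k$ with $l+k\le T$ form a basis of $L(T)$, and the change of basis has determinant one.
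\end{proposition}

\begin{proof}
Along a leaf we have $\partial_t\Psi=-A_t\Psi/(x-t)$. Put $f_s=(A_s\Psi)_{11}/(x-s)$ for $s\in\{0,1,t\}$. Then
\[
\partial_xy=\sum f_s,\qquad \theta y=\sum(x-s)f_s,\qquad \partial_ty=-f_t ,
\]
and $\partial_x^2y=-\sum f_s/(x-s)+\frac12\tr A(x)^2\,y$. With $c=\theta^2-\sum\theta_s^2$, we also have
\[
\tfrac12\tr A(x)^2=\sum\frac{\theta_s^2}{(x-s)^2}+\frac{c}{x(x-1)}+\frac\sigma q .
\]
Eliminating the $f_s$ gives
\begin{equation}\label{e:bpz}
\partial_x^2y+\Big(\frac1x+\frac1{x-1}\Big)\partial_xy-\Big(\sum\frac{\theta_s^2}{(x-s)^2}+\frac{c+\theta}{x(x-1)}\Big)y=\frac{\D y}{q}.
\end{equation}
The coefficient of $x^{\theta-k-2}$ reads
\[
k(k-1-2\theta)\,y_k=\sum_{l<k}\big(P_{kl}\,y_l+Q_{kl}\,\D y_l\big).
\]
Here $P_{kl},Q_{kl}\in\Q[t]$ have degrees at most $k-l$ and $k-l-1$, and $Q_{k,k-1}=1$. The claim follows by induction on $k$.
\end{proof}

\subsection{A zero estimate}\label{ss:zero}
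For $T\ge3$ the space $L(T)$ embeds $\X$ in a projective space, because $t,h_1,h_2,h_3$ determine $\sigma,\dot\sigma,\ddot\sigma$. Write $\deg_T$ for the degree of the closure of a subvariety in this embedding. The obvious bound for $\deg_T\X$ is $CT^3$. We need to save a factor $T$.

\begin{lemma}\label{l:degree}
$\deg_T\X\le CT^2$.
\end{lemma}

\begin{proof}
Let $t_0,\beta$ be indeterminates, and put $t=t_0+\delta$ and $c=t_0(t_0-1)$. Equation \eqref{e:sigma} has a formal solution
\[
\sigma=c\,\delta^{-1}+\beta+\sum_{n\ge1}c_n\delta^n,\qquad c_n\in\C(t_0)[\beta],\quad\deg_\beta c_n\le(n+1)/2 .
\]
Indeed, the coefficients of $\delta^{-6}$ on the two sides are both $4c^4$, and those of $\delta^{-5}$ are both $8c^3(2t_0-1)$. The unknown $c_n$ first occurs at $\delta^{n-5}$, with the factor $4c^3n(n+2)$. For the degree bound, give $\beta$ weight $2$ and $\delta$ weight $-1$. Inductively, all terms of \eqref{e:sigma} then have weight at most $6$.

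It follows that $\sigma/(t(t-1))=\delta^{-1}+\sum_{n\ge0}d_n\delta^n$, where $\deg_\beta d_0=1$ and $\deg_\beta d_n\le n$ for $n\ge1$. So $\tau=\delta+\cdots$, and its coefficient of $\delta^k$ has degree exactly $k-1$ in $\beta$. Therefore, for $k\ge1$, the function $h_k=D^k\tau/\tau$ has a simple pole at $\delta=0$, with residue of degree exactly $k-1$ in $\beta$.

Let $L(T)^m$ be the span of the $m$-fold products of elements of $L(T)$. Its elements have poles of order at most $m$ on this solution. They have degree at most $w=2mT$ in the residues, so they lie in the $\C(t)$-span of
\[
h_k\dot\sigma^a\ddot\sigma^b,\qquad b\in\{0,1\},\quad 2k+2a+3b\le w .
\]
At most $w+1$ of these functions have $k=0$. One with $k\ge1$ has a pole of order $1+2a+3b$, with leading coefficient of degree $k-1$ in $\beta$. These two numbers determine $(k,a,b)$. So a combination of those with $k\ge1$ has pole order at most $m$ only if each of its terms does.

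Hence the $\C(t)$-span of $L(T)^m$ has dimension at most $w+1+mw$. The elements of $L(T)^m$ are polynomials of degree at most $mT$ in $t$, with coefficients in $\C[Z]$. Thus
\[
\dim_\C L(T)^m\le(w+1+mw)(mT+1)\le Cm^3T^2 .
\]
The left side is the Hilbert function of the embedding.
\end{proof}

\begin{lemma}\label{l:curve}
If $T\ge C$, every irreducible curve $Y\subset\X$ through an irreducible point satisfies $\deg_TY\ge T/C$.
\end{lemma}

\begin{proof}
Put $d=\deg_TY$. Every element of $L(T)$ has poles of order at most $d$ on the smooth completion $\overline Y$. If $t$ is not constant on $Y$, the function $t^T$ gives $d\ge T$. So assume that $t$ is constant.

Put $F=\C(Y)$, $u=1/x$ and $\vartheta=x\partial_x$. Eliminate the second unknown from \eqref{e:sys}. The series $f=\sum y_ku^k$ then satisfies
\begin{equation}\label{e:scalar}
\vartheta^2f+a\,\vartheta f+bf=0,\qquad a=2\theta-1-\vartheta A_{12}/A_{12},
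\end{equation}
with $a,b\in F(u)$. Choose $P\ne0$ such that $P,Pa,Pb$ are polynomials in $u$ of degree at most an absolute constant $d_0$. Put $\eta=1/(2d_0)$, and suppose that $d<\eta(T-d_0)$.

Fix $z\in\overline Y$. Give $F(u)$ the multiplicative norm
\[
\Big\|\sum c_ku^k\Big\|_\eta=\max_k e^{-\operatorname{ord}_zc_k-\eta k}.
\]
The operator $\vartheta$ has norm one, so $\|a\|_\eta\le1$. We claim that $\|b\|_\eta\le1$. If not, apply $P(\vartheta^2+a\vartheta+b)$ to $f_T=\sum_{k\le T}y_ku^k$. The last term dominates, so the result has norm $\|Pb\|_\eta\|f_T\|_\eta\ge\|Pb\|_\eta$. But by \eqref{e:scalar} the result has only terms of degree greater than $T$, and these involve only the $y_k$ with $T-d_0<k\le T$. Since $y_k\in L(T)$, its norm is at most $\|Pb\|_\eta\,e^{d-\eta(T-d_0)}$. This contradiction proves the claim.

Consequently $\|b\|_0\le e^{d_0\eta}<e$, and so $\|b\|_0\le1$. Also $\|a\|_0\le1$. Thus $a$ and $b$ are regular at all but finitely many points of $\{z\}\times\mathbb P^1$. Any loop can be moved off these points. So each monodromy trace is holomorphic at every $z\in\overline Y$, and is therefore constant. This is impossible, because an irreducible point is determined by $t$ and these traces.
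\end{proof}

\begin{lemma}\label{l:invariant}
Let $P$ be an irreducible point whose leaf is not algebraic, and let $0\ne s\in L(T)$. Then no irreducible $D$-invariant subvariety $Y$ through $P$ is contained in $\{s=0\}$.
\end{lemma}

\begin{proof}
Such a $Y$ contains the leaf and is not $\X$, so it is a surface. Write $s=\sum_{k\le n}c_k(t)h_k$ with $c_n\ne0$. All the functions $\D^as=c_nh_{n+a}+\cdots$ vanish on $Y$. Choose a point of the leaf, over $t_1$ say, with $c_n(t_1)\ne0$. On a curve in $Y\cap\{t=t_1\}$ through this point, every $h_k$ lies in the span of $h_0,\dots,h_{n-1}$. So $\deg_T$ of this curve stays bounded as $T\to\infty$, contradicting Lemma \ref{l:curve}.
\end{proof}

At an irreducible point $P$, let $I_P$ be the ideal of the leaf in the analytic local ring, and put $\delta=t-t(P)$.

\begin{proposition}\label{p:zero}
There is an absolute integer $C_0\ge1$ with the following property. Let $P_1,\dots,P_J$ be distinct irreducible points whose leaves are not algebraic. Let $T\ge C_0$ and $j\ge1$. If a nonzero $s\in L(T)$ lies in $I_{P_i}^{\,j}+(\delta^{C_0T})$ for every $i$, then $Jj^2\le C_0T$.
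\end{proposition}

\begin{proof}
Let $W_a$ be the common zero set of $s,\D s,\dots,\D^as$. These functions lie in $L(T+a)$. By Lemma \ref{l:invariant}, the field $D$ is generically transverse to each irreducible subvariety of $W_0$ through a point $P_i$.

Suppose that a surface through some $P_i$ lies in $W_a$. Then $s$ vanishes along it to order greater than $a$. In the coordinates $(t,x_1,x_2,\omega)$, the threefold $\X$ is open in a cubic hypersurface and $s$ has degree at most $CT$. So $a\le CT$. Hence for some $a_1\le CT$, the set $W_{a_1}$ has dimension at most one at every $P_i$.

Put $T_1=T+a_1$, and let $f_1,f_2$ be general linear combinations of $s,\dots,\D^{a_1}s$. Suppose that a curve $Y$ through some $P_i$ lies in $W_{a_1+a}$. It is then a component of $\{f_1=f_2=0\}$. Near a general point of $Y$, the leaves through $Y$ sweep out a smooth surface. On this surface $f_1$ and $f_2$ vanish along $Y$ to order greater than $a$. So $Y$ has intersection multiplicity greater than $a$. B\'ezout's inequality \cite[\S12.3]{Ful} gives $a\deg_{T_1}Y\le\deg_{T_1}\X$. By Lemmas \ref{l:degree} and \ref{l:curve}, $a\le CT$.

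Hence for some $a_2\le CT$, each $P_i$ is at most an isolated point of $W_{a_2}$. Take $C_0$ so large that $C_0T\ge a_2+T$. Since $D$ preserves $I_{P_i}$, the functions $s,\dots,\D^{a_2}s$ lie in $I_{P_i}^{\,j}+(\delta^T)$. This ideal has colength at least $j^2T/2$. So three general combinations of these functions have an isolated zero of at least that multiplicity at each $P_i$. B\'ezout's inequality gives
\[
Jj^2T/2\le\deg_{T+a_2}\X\le CT^2 .
\]
Enlarging $C_0$ completes the proof.
\end{proof}

\section{Arithmetic aspect}

\subsection{The deformation at all places}\label{ss:deform}
Fix a counterexample given by $t\in K$ and $A\in Z(K)$. Put
\[
\Lambda_v=10\,\kappa_v\quad(v\mid\infty),\qquad \Lambda_v=p^{1/(p(p-1))}\kappa_v/R_v\quad(v\mid p).
\]
Then $\Lambda_v>1$. Under the hypothesis of Proposition \ref{p:main},
\begin{equation}\label{e:sum}
\sum_vw_v\log\Lambda_v\le CX .
\end{equation}

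Call a finite place \emph{good} if $\kappa_v=1$, the residues are $v$-integral, and $|G_p|_v\le|p|_v$. Almost all places are good. We write $M_v\ge1$ for constants which may depend on the system and may change from line to line, but which equal $1$ at good places. They never depend on the parameters $j$ and $T$. By the definition of $R_v$ and Lemma \ref{l:radius}(2),
\begin{equation}\label{e:Gk}
|G_k/k!|_v\le M_v\Lambda_v^k\qquad(v\nmid\infty).
\end{equation}
At a good place we also have $\Lambda_v\le p^{2/(p(p-1))}$.

Let $A(\delta)\in Z(K[[\delta]])$ be the solution of Schlesinger's equations with $A(0)=A$. Let $A(x,\delta)$ be the corresponding system, with poles $0,1,t+\delta$. Put
\[
\Delta_v=\{|\delta|_v\le\Lambda_v^{-11}\},\qquad\Omega_v=\{|x-t|_v\ge\Lambda_v^{-3}\}.
\]
If $A$ has large height, then $A(\delta)$ may have poles very close to $\delta=0$. The next lemma clears these poles at all places with a single power series. It uses the description of the deformation by a factorization problem and a Toeplitz determinant; compare \cite{Mal, CGL}.

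\begin{lemma}\label{l:gauge}
There exist $\varphi\in1+\delta K[[\delta]]$ and $\Gamma\in\mathrm{SL}_2\big(K[(x-t)^{-1}][[\delta]]\big)$ with
\[
A(x,\delta)=(\partial_x\Gamma)\Gamma^{-1}+\Gamma A(x)\Gamma^{-1}
\]
and the following properties.
\begin{enumerate}
\item For every $v$, the series $\varphi$ is analytic on $\Delta_v$, and $\varphi\Gamma^{\pm1}$ is analytic and bounded on $\Omega_v\times\Delta_v$. Hence $\varphi^2A(\delta)$ is analytic on $\Delta_v$.
\item For good $v$, the norms of $\varphi-1$, $\Gamma-I$ and $A(\delta)-A$ on these domains are less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=x-t$ and
\[
g=\Psi(x-\delta)\Psi(x)^{-1}=\sum_kG_k(x)(-\delta)^k/k! .
\]
Then $\det g=1$. The matrix $g$ is analytic for $\Lambda_v^{-4}\le|u|_v\le\Lambda_v^{-2}$ and $\delta\in\Delta_v$. This is clear for $v\mid\infty$. For finite $v$, we have $|q|_v\ge\Lambda_v^{-6}$ on the annulus, and $q^kG_k$ has degree at most $2k$. So \eqref{e:Gk} gives $|G_k(x)/k!|_v\le M_v\Lambda_v^{10k}$ there. In particular $|g-I|_v<1$ if $v$ is good.

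Let $\Pi_-$ be the projection onto negative powers of $u$, and put $\Pi_+=1-\Pi_-$. We seek $\Gamma=I+\gamma$ with $\Pi_+\gamma=0$ and $\Pi_-(\Gamma g^{-1})=0$. Apply the operator $f\mapsto\Pi_-(fg)$, which is invertible for formal or small $\delta$. The equation becomes
\[
(1-\mathcal K)\gamma=-\Pi_-\big(\Pi_-(g^{-1})\,g\big),\qquad \mathcal K\gamma=\Pi_-\big(\Pi_+(\gamma g^{-1})\,g\big).
\]
The operator $\mathcal K$ is defined over $K[[\delta]]$, vanishes at $\delta=0$, and has finite rank modulo each power of $\delta$. So the solution $\gamma$ and the determinant $\varphi=\det(1-\mathcal K)$ are formal series over $K$.

Normalize the basis $u^{-a}$ on the circle $|u|_v=\Lambda_v^{-3}$. The entries of $\mathcal K$ are then $O(\Lambda_v^{-a-b})$, uniformly on $\Delta_v$. By Fredholm theory (see \cite{Ser} for finite $v$), both $\varphi$ and $\varphi(1-\mathcal K)^{-1}$ are analytic on $\Delta_v$. For good $v$ we have $\|\mathcal K\|<1$, so $|\varphi-1|_v<1$ and $|\gamma|_v<1$.

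Now take an infinite place and small $\delta$. Liouville's theorem gives $\det\Gamma=1$. The matrix $\Gamma\Psi$ outside the circle continues inside it as $(\Gamma g^{-1})\Psi(x-\delta)$. So it solves a Fuchsian system with poles $0,1,t+\delta,\infty$, and it has the same exponents, monodromy and normalization as $\Psi$. This system is $A(x,\delta)$. The statements about $A(\delta)$ follow, since $A_s(\delta)=\Gamma(s)A_s\Gamma(s)^{-1}$ for $s=0,1$ and the sum of the residues is constant.
\end{proof}

\begin{lemma}\label{l:alg}
The leaf through a counterexample is not algebraic.
\end{lemma}

\begin{proof}
Suppose that it is. Choose a residue whose $(1,2)$ entry is nonzero at $\delta=0$. Conjugate $A(\delta)$ by a diagonal matrix so that this entry becomes constant. The entries of the new triple $\widetilde A(\delta)$ are algebraic over $K(\delta)$. Together with $\delta$ they generate the function field $F$ of a curve, on which $\delta$ is a local parameter.

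Let $\widetilde G_p$ be the matrix $G_p$ of the new system, and put $\widetilde q=x(x-1)(x-t-\delta)$. By Lemma \ref{l:gauge}(2), for almost all $v$ and every $\delta\in\Delta_v$, the new system comes from $A(x)$ by a gauge transformation which is integral for the Gauss norm and has integral inverse. So $|\widetilde G_p|_v\le|p|_v$ on $\Delta_v$. Hence the coefficient of $\delta^m$ in $\widetilde q^{\,p}\widetilde G_p$ has norm at most $p^{-1}\Lambda_v^{11m}$. This is less than $1$ for $m<p(p-1)/22$.

The coefficients of the powers of $x$ in $\widetilde q^{\,p}\widetilde G_p$ are integer polynomials of degree at most $2p$ in $t+\delta$ and the entries of $\widetilde A$. They are therefore functions of degree $O(p)$ on the curve. Their reductions vanish to order at least $p(p-1)/22$ at one point, so they are zero for almost all $v$.

Thus the $p$-curvatures of the system over $F$ vanish. Its fourth singular point $t+\delta$ is transcendental, so Theorem \ref{t:known}(3) shows that its monodromy is finite. Specializing $\delta$ to a small transcendental number identifies this monodromy with that of $A$, a contradiction.
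\end{proof}

\subsection{Local estimates}\label{ss:local}
Choose polynomial vector fields $\xi_1,\xi_2,\xi_3$ on $\slt^3$, with coefficients in $\OO_K$, which are tangent to $Z$ and span its tangent space at $A$. Let $\xi^\alpha$ be a word of length less than $j$ in these fields. For a polynomial $f$ on $Z\times\C$, put
\[
f^{[\alpha]}(\delta)=\varphi(\delta)^{\ell j}\,(\xi^\alpha f)\big(A(\delta),t+\delta\big).
\]
Here $\ell$ is a sufficiently large integer, depending only on the degrees of the $\xi_i$.

\begin{proposition}\label{p:local}
Let $k\le T$. The series $s_k^{[\alpha]}$ and $h_k^{[\alpha]}$ are analytic on every $\Delta_v$, and:
\begin{enumerate}
\item if $v$ is good, then $|s_k^{[\alpha]}|_v\le1$ on $\Delta_v$;
\item if $v$ is finite, then $|s_k^{[\alpha]}|_v\le|k!|_v^2\,(M_vT)^j\Lambda_v^{CT}$ on $\Delta_v$;
\item if $v$ is infinite, then $|h_k^{[\alpha]}|_v\le T^k(M_vj)^j\Lambda_v^{CT}$ for $|\delta|_v\le\Lambda_v^{-12}$.
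\end{enumerate}
\end{proposition}

The point is that the uncontrolled constants $M_v$ occur only to the power $j$. Later $j$ will be of the order of $\sqrt T$.

\begin{proof}
We first write $s_k$ by a projection formula of a kind used by Dwork. Let $\nabla=\partial_x-A(x)$ and $\vartheta=x\nabla$ act on column vectors of Laurent series in $1/x$. We claim that on $Z$, the function $s_k$ is the coefficient of $x^{-k}e_1$ in
\begin{equation}\label{e:proj}
\prod_{l=1}^k(\vartheta+\theta+l)\cdot\prod_{l=1}^k(\vartheta-\theta-1+l)\;e_1 .
\end{equation}
Indeed, work with power series in $1/x$ modulo $x^{-k}e_2$ and $O(x^{-k-1})$. There $\vartheta$ is triangular, with the distinct eigenvalues $-\theta-l$ $(0\le l\le k)$ and $\theta-l$ $(0\le l<k)$. The operator in \eqref{e:proj} is $k!(-2\theta)_k$ times the projection to the eigenvalue $-\theta$. This projection sends $e_1$ to $x^{-\theta}\Psi e_1$, which proves the claim.

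Formula \eqref{e:proj} extends $s_k$ to a polynomial on $\slt^3\times\C$ with coefficients in $\Z[\theta]$. With Lemma \ref{l:gauge}(2), this gives (1).

Next we replace $A(\delta)$ by $A(\delta)+E$, where $E\in\slt^3$ is indeterminate. Let $E(x)$ be the corresponding change of $A(x,\delta)$, and let $\nabla_0$ be the operator of the original system. By Lemma \ref{l:gauge},
\[
\nabla=\Gamma(\nabla_0-\widetilde E)\Gamma^{-1},\qquad\widetilde E=\Gamma^{-1}E(x)\Gamma .
\]
So the part of \eqref{e:proj} of degree $m$ in $E$ contains only $2m+2$ factors $\Gamma^{\pm1}$. It becomes analytic on $\Delta_v$ after multiplication by $\varphi^{2m+2}$. The word $\xi^\alpha$ is a combination of partial derivatives of order less than $j$, whose coefficients are polynomials over $\OO_K$ of degree $O(j)$. Hence $s_k^{[\alpha]}$ is analytic on $\Delta_v$ for a suitable $\ell$. By Proposition \ref{p:bases}, so is $h_k^{[\alpha]}$.

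For (2), we use the identity
\[
\prod_{l=1}^k(\vartheta+c+l)=k!\sum_{n\le k}\binom{c+k}{k-n}\frac{x^n\nabla^n}{n!}
\]
with $c=\theta$ and $c=-\theta-1$. The binomial coefficients have norm at most $\max(1,|\theta|_v)^{2k}$. This is at most $\Lambda_v^{CT}$ by Lemma \ref{l:radius}(3).

Measure Laurent series on the circle $|x|_v=\Lambda_v^2$, which lies in $\Omega_v$. Since $\nabla_0=\Psi\partial_x\Psi^{-1}$ and $\det\Psi=1$,
\[
\frac{\nabla_0^n}{n!}=\sum_i\frac{\operatorname{adj}G_i}{i!}\,\frac{\partial_x^{n-i}}{(n-i)!} .
\]
By \eqref{e:Gk}, this operator has norm at most $M_v\Lambda_v^{Cn}$. As power series in a variable $z$, we have
\[
e^{z(\nabla_0-\widetilde E)}=e^{z\nabla_0}\sum_{m\ge0}I_m,\qquad I_0=1,\quad I_m=-\int_0^ze^{-z\nabla_0}\widetilde E\,e^{z\nabla_0}I_{m-1}\,dz .
\]
Up to degree $T$ in $z$, each integration costs a factor of at most $T$. So for $n\le T$, the part of degree $m$ in $E$ of $\varphi^{2m}(\nabla_0-\widetilde E)^n/n!$ has norm at most $M_v^{m+1}T^m\Lambda_v^{Cn}$. Insert this in the two products in \eqref{e:proj}. Each product supplies a factor $k!$, and the two degrees in $E$ add up to less than $j$. This gives (2).

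For (3), choose $r\in[\Lambda_v^{-12},\Lambda_v^{-11}]$ such that $\varphi$ has no zero on $|\delta|_v=r$. Let $U\subset\slt^3\times\C$ be a small neighbourhood of the compact set
\[
\{(A(\delta),t+\delta):|\delta|_v=r\}.
\]
By Miwa's theorem \cite{Miwa}, the tau function of a non-resonant system is holomorphic on the universal cover of $\C\setminus\{0,1\}$. For initial data $(A',t')\in U$, normalize it by $\tau(t')=1$. It is then holomorphic on the disc of radius $2\Lambda_v^{-2}$ about $t'$, and by Hartogs' lemma it is jointly holomorphic in the initial data. After shrinking $U$, it is uniformly bounded on the disc of radius $\Lambda_v^{-2}$.

Since $h_k=D^k\tau/\tau$, Cauchy's estimates give $|h_k|_v\le M_vT^k\Lambda_v^{CT}$ on $U$. Applying $\xi^\alpha$ costs a further factor $(M_vj)^j$ on the compact set. This proves (3) on $|\delta|_v=r$, and the maximum principle gives it inside.
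\end{proof}

\subsection{The determinant}\label{ss:det}

\begin{proof}[Proof of Proposition \ref{p:main}]
We may assume that $J\ge4C_0$. Choose a number field $K$ over which all $J$ systems are defined, and index the objects of \S\ref{ss:deform} and \S\ref{ss:local} by $i=1,\dots,J$. We keep these systems fixed and let $j\to\infty$. Put
\[
T=\lfloor Jj^2/(2C_0)\rfloor\ge j^2,\qquad \nu=\dim L(T)=(T+1)(T+2)/2 .
\]

Form a matrix over $K$ as follows. Its rows are indexed by the pairs $(l,k)$ with $l+k\le T$. Its columns are indexed by the triples $(i,\alpha,m)$, where $\alpha$ has length less than $j$ and $0\le m<C_0T$. The entry is the coefficient of $\delta^m$ in $(t_i+\delta)^ls_k^{[\alpha]}$, formed for the $i$-th system.

A linear relation among the rows would give a nonzero $s\in L(T)$ whose derivatives $\xi^\alpha s$ all vanish modulo $\delta^{C_0T}$ along each deformation. Then $s\in I_{P_i}^{\,j}+(\delta^{C_0T})$ at the corresponding points $P_i\in\X$. Since $Jj^2>C_0T$, this contradicts Proposition \ref{p:zero} and Lemma \ref{l:alg}. So there is a nonzero $\nu\times\nu$ minor $\mathfrak d\in K$.

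By Proposition \ref{p:bases}, $\mathfrak d$ does not change if every $s_k$ is replaced by $h_k$. We use the $h_k$ at the infinite places and the $s_k$ at the finite places.

Let $\lambda_v$ be the average of $\log\Lambda_{i,v}$ over the chosen columns. By \eqref{e:sum}, $\sum w_v\lambda_v\le CX$. The average of $k$ over the rows is $T/3$. In a column of the $i$-th system, multiplying by $(t_i+\delta)^l$ and extracting the coefficient of $\delta^m$ costs a factor of at most $\Lambda_{i,v}^{CT}$.

For $v\mid\infty$, Proposition \ref{p:local}(3) gives
\[
\frac{\log|\mathfrak d|_v}{\nu T}\le\frac13\log T+C\lambda_v+o(1).
\]
For $v\mid p$ with $p\le T/j$, we have $|k!|_v^2\le T^2p^{-2k/p}$. So Proposition \ref{p:local}(2) gives
\[
\frac{\log|\mathfrak d|_v}{\nu T}\le-\frac23\,\frac{\log p}{p}+C\lambda_v+\frac{(j+2)\log T}{T}+\frac jT\max_i\log M_{i,v}.
\]
The last term is zero for almost all $v$, and its sum over $v$ tends to zero. For large $j$, the places with $p>T/j$ are good for all $J$ systems. There Proposition \ref{p:local}(1) gives
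\[
\frac{\log|\mathfrak d|_v}{\nu T}\le C\lambda_v .
\]

By Mertens' theorem, $\sum_{p\le T/j}(\log p)/p\ge\log(T/j)-C$. Since $T/j\ge\sqrt T$, there are at most $CT/(j\log T)$ primes up to $T/j$. The product formula for $\mathfrak d$ now yields
\[
0\le\frac13\log T-\frac23\log\frac Tj+CX+o(1)=-\frac13\log\frac T{j^2}+CX+o(1).
\]
As $j\to\infty$, the ratio $T/j^2$ tends to $J/(2C_0)$. Hence $\log J\le CX$. This completes the proofs of Proposition \ref{p:main} and of Theorems \ref{t:count} and \ref{t:crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lame}]
The companion matrix satisfies $|G|_v\le|2d|_v^{-2}$. By Lemma \ref{l:radius}(1) and (2),
\[
\log N(V)\le2\log(2d)+\sum_{p\text{ bad}}\frac{\log p}{p-1}+\sum_p\frac{\log p}{p(p-1)}\le C\log(2ds).
\]
By Theorem \ref{t:count}, it remains to show that for fixed $n$ and $t$ a counterexample determines $B$. By Lemma \ref{l:normal}, $n\notin\frac12+\Z$.

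Let $(y_1,y_2)$ and $(z_1,z_2)$ be bases of solutions for $B$ and $B'$ with the same monodromy. Then $(y_1z_2-y_2z_1)/\sqrt q$ is single valued. The exponents are $0,\frac12$ at $0,1,t$ and $-\frac n2,\frac{n+1}2$ at $\infty$. So this function is entire and vanishes at $\infty$, and it is therefore zero. Thus $y_1/y_2=z_1/z_2$, and comparing Schwarzian derivatives gives $B=B'$. The last assertion follows by taking Galois conjugates.
\end{proof}

\begin{remark}
The gain $\frac13\log J$ comes entirely from the number of counterexamples. In Theorem \ref{t:crit} they are supplied by Galois conjugation. For a single equation over $\Q$ the determinant gives no contradiction. To prove the full conjecture for Heun modules, it would suffice to answer the following question positively.
\end{remark}

\begin{center}
\emph{Does one counterexample give rise to infinitely many with $H(t)N(V)$ bounded?}
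\end{center}

\end{document}
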